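# A counterexample to Ledet's conjecture on essential dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ledet conjectured that $\mathbb Z/p^n$ has essential dimension $n$ over every field of characteristic $p$. We show that the conjecture is false over every field of characteristic 2. Over $\overline{\mathbb F}_2$, the group $\mathbb Z/8$ has essential dimension 2, and $\mathbb Z/2^n$ has essential dimension at most $\lceil 2n/3\rceil$. The proof uses an explicit elliptic surface with an automorphism of order 8.

## 1. Introduction

The essential dimension $\operatorname{ed}_{k_0}(G)$ of a finite group $G$ is the least $d$ such that every $G$-torsor over a field $K\supset k_0$ descends to a subfield of transcendence degree at most $d$ over $k_0$ [BR]. For $p$-groups, Karpenko and Merkurjev [KM] determined it when $k_0$ contains a primitive $p$th root of unity. Meyer and Reichstein [MR] turned their theorem into an explicit formula.

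In characteristic $p$, even the cyclic case has remained open. By Artin–Schreier–Witt theory, $\mathbb Z/p^n$-torsors over $K$ are classified by $W_n(K)/\wp W_n(K)$, where $\wp=\mathrm{Frob}-1$. So $n$ parameters suffice.

**Ledet's conjecture** ([L1]; see [BRV, Conjecture 4.1]). *If $\operatorname{char}k_0=p$, then $\operatorname{ed}_{k_0}(\mathbb Z/p^n)=n$.*

The best previously known bounds for $n\ge2$ were Ledet's [L1, L2]:
$$2\le \operatorname{ed}_{k_0}(\mathbb Z/p^n)\le n .$$
Reichstein and Vistoli [RV] showed that the essential dimension at $p$ is only 1. Brosnan, Reichstein and Vistoli [BRV] showed that the conjecture would imply new lower bounds over $\mathbb C$. Shukla [S] recently studied the effect of finite extensions of bounded degree. He records the conjecture as open for all $n\geq 3$, including the question whether $\operatorname{ed}(\mathbb Z/8)$ is 2 or 3.

**Theorem A.** *Let $k_0$ be a field of characteristic 2.*

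1. *If $k_0$ contains $\overline{\mathbb F}_2$, or is not algebraic over $\mathbb F_2$, then*
$$\operatorname{ed}_{k_0}(\mathbb Z/8)=2\qquad\text{and}\qquad \operatorname{ed}_{k_0}(\mathbb Z/2^n)\le\lceil 2n/3\rceil\ \text{ for all }n.$$
2. *For arbitrary $k_0$, we have $\operatorname{ed}_{k_0}(\mathbb Z/2^n)\le\lceil 2n/3\rceil+1$.*

Thus the conjecture fails for all $n\ge3$ in the first case, and for all $n\ge 6$ over every field of characteristic 2. Over $\overline{\mathbb F}_2$ the two parameters can be taken to be free.

**Theorem B.** *There is a Witt vector $f\in W_3(\overline{\mathbb F}_2(x,z))$ such that, for every field $K\supset\overline{\mathbb F}_2$, every class in $W_3(K)/\wp W_3(K)$ is represented by $f(x_0,z_0)$ for some $x_0,z_0\in K$.*

The plane Cremona group has no element of order 8 in characteristic 2 [D1, Theorem 1]. Hence the inequality "Cremona dimension $\le$ essential dimension", conjectured over $\mathbb C$ by Dolgachev [D2], fails over $\overline{\mathbb F}_2$. We do not decide Ledet's conjecture for odd $p$, nor the value of $\operatorname{ed}_{\mathbb F_2}(\mathbb Z/8)$.

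**Method.** We construct an elliptic surface $Y$ with a free action of $\mathbb Z/8$ and find a rational point on each of its twists. Multisections of a genus one fibration can be added, but their sum lives on a fibre product, which usually has large genus. For covers of the affine line given by additive polynomials, connected fibre products are again affine lines. This lets us take traces of multisections without losing rationality.

Together with a fixed-point argument as in [RV], taking traces reduces the problem to a single twist over a valued field (§7). We solve that case by halving a sum of explicit points (§6). The required divisibility by 2 comes from a five-term relation (§§3–5).

**Conventions.** All fields have characteristic 2, and $\wp(x)=x^2+x$. We write $K^{\rm perf}$ for the perfect closure of $K$ and $\Gamma_K$ for its absolute Galois group. Homomorphisms from $\Gamma_K$ are continuous.

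## 2. The surface

For $b\neq0$, let $E$ be the closure in $\mathbb P^1\times\mathbb P^1$ of the curve
$$\wp(u)\,\wp(v)=b .$$
It is smooth of genus one. The function $x=u^2\wp(v)=bu/(u+1)$ satisfies $x+b^2/x=\wp(v)$. So $(x,y)=(x,xv)$ identifies $E$ with the elliptic curve $y^2+xy=x^3+b^2x$, with origin $(u,v)=(1,\infty)$.

The automorphism $(u,v)\mapsto(v+1,u)$ has order 4 and no fixed point. It is therefore translation by a point $T$ of order 4. We have $T=(\infty,1)$ and $x(T)=b$. The only point of order 2 is $2T$, where $x=0$. In the coordinates $(u,v)$,
$$-(u,v)=(u,v+1),\qquad (u,v)+T=(v+1,u),\qquad T-(u,v)=(v,u). \tag{2.1}$$

The following descent map is standard (cf. [V]).

**Lemma 2.1.** *Let $L\ni b$ be a perfect field. Define $\partial:E(L)\to L/\wp L$ by $\partial R=[x(R)]$ and $\partial 0=0$. Then $\partial$ is a homomorphism with kernel $2E(L)$.*

*Proof.* The $x$-coordinates of the three points on a line of slope $c$ sum to $\wp(c)$. So $\partial$ is a homomorphism, and it kills $2E(L)$.

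Suppose $\partial R=0$ and $R\ne0,2T$. Write $x(R)=\wp(w)^2$. Since $x+b^2/x=\wp(v)$, we can also write $b^2/x(R)=\wp(z)$. Then $x_1=\wp(w)z$ satisfies $x_1+b^2/x_1=\wp(w)$, so $R_1=(x_1,x_1w)$ lies on the Weierstrass curve. The tangent at $R_1$ has slope $w^2$. Hence $x(2R_1)=\wp(w^2)=x(R)$, and $R=\pm2R_1$. ∎

From now on $k$ is algebraically closed and $m\in k\setminus\mathbb F_2$. Put
$$b=\wp(s)\,\wp(s+m).$$
Let $Y=Y_m$ be the total space of $E$ over $\operatorname{Spec}k[s,1/b]$. It has the section $P=P(s)=(s,s+m)$, and $P(s+m)=T-P(s)$ by (2.1). Define
$$g:Y\to Y,\qquad g(s,R)=(s+m,\;R-P(s)).$$
Then $g^2(s,R)=(s,R-T)$. So $g$ generates a free action of $\mathbb Z/8$.

**Theorem 2.2.** *Let $K\supset k$ be perfect and let $\tau:\Gamma_K\to\mathbb Z/8$ be a homomorphism. There is $\xi\in Y(\overline K)$ with $\gamma\xi=g^{\tau(\gamma)}\xi$ for all $\gamma\in\Gamma_K$.*

The proof occupies §§3–7.

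## 3. Additive covers

Let $\Omega\supset k$ be algebraically closed and let $b$ be transcendental over $\Omega$. For $\lambda\in\Omega$, let $\theta_\lambda$ be a root of $\wp(\theta)=\lambda b$. For an additive subgroup $\Lambda\subset\Omega$, put
$$\Omega_\Lambda=\Omega(b)(\theta_\lambda:\lambda\in\Lambda).$$
By Artin–Schreier theory, $\operatorname{Gal}(\Omega_\Lambda/\Omega(b))=\operatorname{Hom}(\Lambda,\mathbb F_2)$. Let $\mathcal L$ be the perfect closure of the union of these fields.

**Lemma 3.1.**

(a) *If $\Lambda$ is finite, then $\Omega_\Lambda=\Omega(w)$, with $b$ an additive polynomial in $w$.*

(b) *There is an $\Omega$-subspace $\mathcal A\subset\mathcal L$, containing $1$ and $b$, that is closed under squares, square roots, and taking preimages under $\wp$.*

*Proof.* Suppose $\Omega_\Lambda=\Omega(w)$ and $b=\sum b_iw^{2^i}$. For every $\lambda\in\Omega$,
$$\lambda b=c(\lambda)w+\wp(h(w)),\qquad c(\lambda)=\sum(\lambda b_i)^{2^{-i}},$$
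with $h$ an additive polynomial depending on $\lambda$. The map $c:\Omega\to\Omega$ is surjective, and its kernel is $\Lambda$. If $\lambda\in\Lambda$, then $\theta_\lambda\in h(w)+\mathbb F_2$. If $\lambda\notin\Lambda$, then $w'=\theta_\lambda+h(w)$ satisfies $w=\wp(w')/c(\lambda)$, so it generates $\Omega_{\Lambda+\mathbb F_2\lambda}$. Induction proves (a).

The generator $w$ is unique up to an affine change, because its pole is the unique pole of $b$. Let $\mathcal A_\Lambda$ be the span of $1$ and the $w^{2^i}$ for $i\in\mathbb Z$. These spaces increase with $\Lambda$. Their union $\mathcal A$ contains every $\theta_\lambda$. Modulo $\wp\mathcal A_\Lambda$, every element of $\mathcal A_\Lambda$ is congruent to a scalar multiple of $w$, hence to some $\lambda b=\wp(\theta_\lambda)$. So $\wp\mathcal A=\mathcal A$, which gives (b). ∎

Write $[\ \cdot\ ]$ for classes in $H=\mathcal L/\wp\mathcal L$. Elements of $\mathcal A$ have class zero. For $\ell=\wp(\theta)$ and $\ell'=\wp(\theta')$ in $\mathcal A$, define
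$$\langle\ell,\ell'\rangle=[\theta\ell'],\qquad q(\ell)=\langle\ell,\ell\rangle=[\theta^3].$$
The pairing is well defined and biadditive. The identity $\wp(\theta\theta')=\theta\ell'+\theta'\ell+\ell\ell'$ gives
$$\langle\ell,\ell'\rangle+\langle\ell',\ell\rangle=[\ell\ell'],\qquad q(\ell+\ell')=q(\ell)+q(\ell')+[\ell\ell']. \tag{3.1}$$
Also $q(\ell^2)=q(\ell)$. For $c\in\Omega$ we have $q(\ell+c)=q(\ell)$, and $q(c\ell)$ is additive in $c$.

For $y\in\mathcal A$ and $\lambda\in\Omega^\times$, define
$$\varphi_y(\lambda)=q(x),\qquad\text{where } x^2+\lambda^{-1/2}x=y .$$
This does not depend on the root $x\in\mathcal A$. Put $\varphi=\varphi_b$. For $\alpha\in\Omega^\times$, put
$$\psi_\alpha(\lambda)=\lambda+\lambda^2/\alpha=\alpha\,\wp(\lambda/\alpha).$$
For $\lambda'\neq0$, the two roots of $\psi_\alpha(\lambda)=\lambda'$ have sum $\alpha$, and their reciprocals have sum $1/\lambda'$.

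**Lemma 3.2.**

(a) *For $\rho\ne0,1$, we have $\varphi_y(\rho+\rho^{-1})=q(y)+\langle\rho y,\rho^{-1}y\rangle$.*

(b) *If $x^2+\alpha^{-1/2}x=b$ and $\lambda\ne0,\alpha$, then*
$$\varphi(\alpha)+\varphi(\lambda)+\varphi(\lambda+\alpha)=\varphi_x\big(\psi_\alpha(\lambda)^{1/2}\big).$$

*Proof.* (a) Put $a=\rho^{1/2}$ and $\mu=1/(a+a^{-1})$, and let $x^2+\mu x=y$. Then $a+\mu=\rho\mu$, and
$$\rho y=\wp(ax)+\mu x,\qquad \rho^{-1}y=\wp(x/a)+\mu x .$$
By (3.1),
$$\langle\rho y,\rho^{-1}y\rangle=[(a+\mu)\rho^{-1}xy]+\langle\rho^{-1}y,\mu x\rangle=[\mu xy]+q(\mu x).$$
On the other hand, $q(x)=q(x^2)=q(y+\mu x)=q(y)+q(\mu x)+[\mu xy]$.

(b) Let $\mu_1,\mu_2,\mu_3$ be the inverse square roots of $\alpha,\lambda,\lambda+\alpha$. For $\{i,j,l\}=\{1,2,3\}$, put $\nu_i=(\mu_j\mu_l/\mu_i)^{1/2}$. Then $\mu_i=\nu_j\nu_l$ and $\sum\nu_i=\nu_1\nu_2\nu_3\sum\mu_i^{-1}=0$.

Choose $w$ with $w^2+\nu_1w=x$, and put $x_i=w^2+\nu_iw$. The expression
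$$x_i^2+\mu_ix_i=w(w+\nu_1)(w+\nu_2)(w+\nu_3)$$
is independent of $i$, so it equals $b$. The left side of (b) is therefore
$$\sum_i q(x_i)=\sum_i\big(q(w)+q(\nu_iw)+[\nu_iw^3]\big)=q(w).$$
Finally, $q(w)=\varphi_x(\nu_1^{-2})$ and $\nu_1^{-2}=\psi_\alpha(\lambda)^{1/2}$. ∎

## 4. Pentagons

A *cycle* is a family $(\rho_j)_{j\in\mathbb Z/5}$ in $\Omega\setminus\{0,1\}$ such that
$$\rho_{j-1}+\rho_j+\rho_{j+1}=1/\rho_j . \tag{4.1}$$
This is a recurrence of McMillan type [M]. The associated *pentagon* is the family
$$\lambda_j=\rho_j+\rho_j^{-1}=\rho_{j-1}+\rho_{j+1}.$$
Clearly $\lambda_j\neq0$ and $\sum\lambda_j=0$. Multiplying (4.1) by $\rho_j$ and summing gives $\sum\rho_j^2=1$. Hence
$$\sum\rho_j=1,\qquad 1/\rho_j=1+\rho_{j+2}+\rho_{j+3}. \tag{4.2}$$

**Lemma 4.1.**

(a) *The map $(\rho_j)\mapsto(\rho_0,\rho_1)$ is a bijection from cycles to pairs $(x,y)$ of nonzero elements with $(x+y)(1+xy)=1$.*

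(b) *Every $\rho_0\ne0,1$ starts exactly two cycles, which are of the form $(\rho_j)$ and $(\rho_{-j})$. The family $(1/\rho_{2j})$ is also a cycle.*

(c) *Every nonempty subsum of $\lambda_1+\dots+\lambda_4$ is nonzero. Prescribing its value leaves only finitely many pentagons. If the value lies in $k$, so do all the $\lambda_j$.*

*Proof.* (a) A cycle is determined by $(x,y)=(\rho_0,\rho_1)$. Put $w=x+y$. By (4.2), $1/\rho_3=1+w$, so $w\ne0,1$, and
$$\frac{w}{xy}=\frac1x+\frac1y=\rho_2+\rho_4=1+w+\rho_3=\frac{w^2}{1+w}.$$
This gives $w(1+xy)=1$.

Conversely, that equation implies
$$(1+x+y)(1+xy)=xy,\qquad(1+x)(1+y)(1+xy)=x^2y^2. \tag{4.3}$$
By these identities, the five elements
$$x,\quad y,\quad \frac{1+y}{xy},\quad\frac{1+xy}{xy},\quad\frac{1+x}{xy}$$
differ from 0 and 1 and satisfy (4.2). Hence they satisfy (4.1).

(b) The equation in (a) can be written
$$\rho_1^2+\lambda_0\rho_1+1+\rho_0^{-1}=0. \tag{4.4}$$
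It has two distinct nonzero roots. The cycles $(\rho_j)$ and $(\rho_{-j})$ differ because $\rho_1+\rho_4=\lambda_0\neq0$. Adding three instances of (4.1) gives $\rho_{i-2}^{-1}+\rho_i^{-1}+\rho_{i+2}^{-1}=\rho_i$, which proves the last assertion.

(c) Since $\sum\lambda_j=0$, each such subsum equals one of
$$\lambda_j=\rho_j+\rho_j^{-1},\qquad\lambda_j+\lambda_{j+1}=1+\rho_{j+3},\qquad\lambda_{j-1}+\lambda_{j+1}=1+\rho_j^{-1}. \tag{4.5}$$
These are nonzero. Their values determine an entry of the cycle up to at most two choices. Now apply (b) and (4.4). ∎

For $\lambda\in\Omega^\times$, put $\Phi(\lambda)=(\lambda,\varphi(\lambda))\in\Omega\oplus H$.

**Proposition 4.2.** *For every pentagon $(\lambda_j)$ and every $\alpha\in\Omega^\times$,*
$$\sum_j\Phi(\lambda_j)=0, \tag{4.6}$$
$$\sum_j\ \sum_{\psi_\alpha(\lambda)=\lambda_j}\Phi(\lambda)=\Phi(\alpha). \tag{4.7}$$

*Proof.* Both identities are clear in the first component. For $y\in\mathcal A$, the pairing $(c,c')\mapsto\langle cy,c'y\rangle$ on $\Omega$ is symmetric by (3.1). Lemma 3.2(a) and (4.1) give
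$$\sum_j\varphi_y(\lambda_j)=q(y)+\sum_j\big\langle\rho_jy,(\rho_{j-1}+\rho_j+\rho_{j+1})y\big\rangle=q(y)+\sum_jq(\rho_jy).$$
This vanishes because $\sum\rho_j=1$. Taking $y=b$ proves (4.6).

By Lemma 3.2(b), the second component of the left side of (4.7) is $5\varphi(\alpha)+\sum_j\varphi_x(\lambda_j^{1/2})$. The last sum vanishes because $(\lambda_j^{1/2})$ is a pentagon. ∎

## 5. Balanced orbits

Now let $\Omega$ be the algebraic closure of $k(t)$ in $\overline{k((t))}$, with the $t$-adic absolute value. Call $a\in\Omega$ *small*, *integral* or *large* if $|a|<1$, $|a|\le1$ or $|a|>1$, respectively.

Choose an element $\sigma$ of the wild inertia group of $k((t))$ that exchanges the two roots of $\wp(\theta)=1/t$. It acts isometrically on $\Omega$, and its orbits have finite 2-power length. If $a$ is integral, then $\sigma a+a$ is small.

Let $F=\Omega^\sigma$, a perfect field. Define an additive map
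$$\operatorname{Tr}:F\to\mathbb F_2,\qquad\operatorname{Tr}(a)=\sigma\theta+\theta\quad\text{where }\wp(\theta)=a.$$
It vanishes on integral elements. It also satisfies $\operatorname{Tr}(a^2)=\operatorname{Tr}(a)$ and $\operatorname{Tr}(1/t)=1$.

**Lemma 5.1.**

(a) *If $\lambda_0$ is small in a pentagon, then $\lambda_1,\dots,\lambda_4$ are large and their differences are integral.*

(b) *Let $\lambda_0\in F^\times$ with $\operatorname{Tr}(1/\lambda_0)=1$. In a pentagon starting with $\lambda_0$, the other four entries are large and form one $\sigma$-orbit.*

(c) *For every large $\beta\in F$, there is a pentagon in $F$ with $\lambda_1=\beta$ and $\lambda_0$ small. It depends continuously on $\beta$.*

*Proof.* (a) Here $1+\rho_0$ is small, so the roots $\rho_1,\rho_4$ of (4.4) are small. By (4.1), $\rho_2$ and $\rho_3$ are large. Thus $\lambda_1,\dots,\lambda_4$ are large. By (4.5), their consecutive differences are $1+\rho_4$, $1+\rho_0$ and $1+\rho_1$.

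(b) The hypothesis forces $\lambda_0$ to be small. We have $\wp(1/(1+\rho_0))=1/\lambda_0$, so $\sigma\rho_0=1/\rho_0$. By Lemma 4.1(b), $\sigma\rho_j=1/\rho_{cj}$ for all $j$, where $c=2$ or $c=-2$. Hence $\sigma\lambda_j=\lambda_{cj}$.

(c) Let $y$ be the small root of $y+1/y=\beta$. Let $x$ be the root of $x^2+\beta x+1+1/y=0$ with $|x|=1$. In both equations the other root is large. So $x$ and $y$ are fixed by $\sigma$ and depend continuously on $\beta$. They define a cycle by Lemma 4.1(a), and $1+x$ is small by (4.3). ∎

Let $\varepsilon:F\to\mathbb F_2$ be any additive map. Call a $\sigma$-orbit $O\subset\Omega^\times$ *balanced* if
$$\varepsilon\Big(\sum_{\lambda\in O}\lambda\Big)=\operatorname{Tr}\Big(\sum_{\lambda\in O}\lambda^{-1}\Big).$$
Let $\mathcal B_\varepsilon\subset\Omega\oplus H$ be the subgroup generated by the sums $\sum_{\lambda\in O}\Phi(\lambda)$ over balanced orbits.

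**Lemma 5.2.** *If $\alpha\in F$ is small and $\varepsilon(\alpha)=1$, then $\Phi(\alpha)\in\mathcal B_\varepsilon$.*

*Proof.* We first find $x\in F$ with $\operatorname{Tr}(x)=\operatorname{Tr}(1/(\alpha x))=1$. Put $c=\alpha^{-1/2}$. If $\operatorname{Tr}(c)=1$, take $x=c$. Otherwise take $x=c+a$, where $a=t^{-1/2^n}$ and $n$ is so large that $|a|^2\le|c|$. Then $\operatorname{Tr}(x)=1$, and $x+c^2/x=a^2/x$ is integral, as required.

Take a pentagon with $\lambda_0=1/x$, so that $\operatorname{Tr}(1/\lambda_0)=\operatorname{Tr}(\lambda_0/\alpha)=1$. We show that the ten roots in (4.7) form two balanced orbits.

The two roots over $\lambda_0$ are exchanged by $\sigma$, since $\operatorname{Tr}(\lambda_0/\alpha)=1$. They form a balanced orbit, since $\varepsilon(\alpha)=1=\operatorname{Tr}(1/\lambda_0)$.

Let $\alpha\theta$ be a root over $\lambda_1$. By Lemma 5.1(b),
$$\wp(\theta+\sigma\theta+\sigma^2\theta+\sigma^3\theta)=\lambda_0/\alpha .$$
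Therefore $\sigma^4\theta=\theta+1$, and the other eight roots form one orbit. Their sum is $4\alpha=0$. The sum of their reciprocals is $\sum_{j\ne0}1/\lambda_j$, which is small. So this orbit is balanced too. ∎

**Lemma 5.3.** *Let $\beta\in F$ be large. Let $\delta\in F^\times$ satisfy $\operatorname{Tr}(1/\delta)=1$ and $\varepsilon(\delta)=0$. Then $\Phi(\beta)+\Phi(\beta+\delta)\in\mathcal B_\varepsilon$.*

*Proof.* In a pentagon starting with $\delta$, the other four entries form an orbit of large elements with sum $\delta$. This orbit is balanced, so $\Phi(\delta)\in\mathcal B_\varepsilon$ by (4.6).

Now take a pentagon with $\lambda_0=\psi_\beta(\delta)$. Since $\delta$ is small and $1/\lambda_0=1/\delta+1/(\beta+\delta)$, Lemma 5.1(b) applies. Consider (4.7) with $\alpha=\beta$. The roots over $\lambda_0$ are $\delta$ and $\beta+\delta$. The other eight roots are large, because their images under $\psi_\beta$ are large.

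Let $\lambda$ be one of these eight, and put $\kappa=(\lambda+\sigma^2\lambda)/\beta$. By Lemma 5.1(a), $\wp(\kappa)$ is integral, and hence so is $\kappa$. Therefore
$$a=\lambda+\sigma\lambda+\sigma^2\lambda+\sigma^3\lambda=\beta(\kappa+\sigma\kappa)$$
satisfies $|a|<|\beta|$. But $\psi_\beta(a)=\lambda_0$, so $a=\delta$. In particular $\sigma a=a$, which gives $\sigma^4\lambda=\lambda$.

Thus the eight roots form two orbits of large elements, each with sum $\delta$. Both are balanced, and (4.7) gives the result. ∎

**Proposition 5.4.** *Let $\varepsilon_0:k\to\mathbb F_2$ be additive, and let $\alpha\in k$ satisfy $\varepsilon_0(\alpha)=1$. Then $\varepsilon_0$ extends to an additive map $\varepsilon:F\to\mathbb F_2$ such that $\Phi(\alpha)\in\mathcal B_\varepsilon$.*

*Proof.* By Lemma 5.1(c), there is a pentagon in $F$ with $\lambda_1=\psi_\alpha(1/t)$ and $\lambda_0$ small. We have $\operatorname{Tr}(\lambda_1/\alpha)=0$, so $\operatorname{Tr}(\lambda_j/\alpha)=0$ for all $j$ by Lemma 5.1(a). Hence the ten roots in (4.7) lie in $F$.

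Call the roots over $\lambda_j$ by the names $\beta_j$ and $\beta_j+\alpha$, with $\beta_0$ small. The elements $\beta_1,\dots,\beta_4$ are large, and their sum is a root over $\lambda_0$. Changing the choice of $\beta_4$ if necessary, we may assume
$$\beta_1+\beta_2+\beta_3+\beta_4=\beta_0+\alpha .$$
By Lemma 4.1(c), $\beta_1,\dots,\beta_4$ are $\mathbb F_2$-independent modulo $k$. Extend $\varepsilon_0$ to $D_0=k+\sum\mathbb F_2\beta_i$ by setting $\varepsilon(\beta_i)=1$ for $1\le i\le4$. Then also $\varepsilon(\beta_0)=1$.

For $i=1,\dots,4$ in turn, we extend $\varepsilon$ from $D_{i-1}$ to a group $D_i$ that contains $k$ with finite index. Put $\delta_i=t^{2^n}$, and let $(\lambda_{i,j})_j$ be the pentagon of Lemma 5.1(c) with $\lambda_{i,1}=\beta_i+\delta_i$.

For large $n$, the elements $\lambda_{i,1},\dots,\lambda_{i,4}$ are $\mathbb F_2$-independent modulo $D_{i-1}$. Indeed, each nonempty subsum converges as $n\to\infty$. Distinct elements of a coset of $k$ are at distance 1, so the subsum takes only finitely many values in $D_{i-1}$. By Lemma 4.1(c), it takes each value only finitely often.

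Fix such an $n$. Let $D_i$ be generated by $D_{i-1}$ and these four elements, and set
$$\varepsilon(\lambda_{i,1})=1,\qquad\varepsilon(\lambda_{i,2})=\varepsilon(\lambda_{i,3})=\varepsilon(\lambda_{i,4})=0 .$$
Then $\varepsilon(\delta_i)=0$ and $\varepsilon(\lambda_{i,0})=1$. Finally, extend $\varepsilon$ arbitrarily from $D_4$ to $F$.

For $j=2,3,4$, the singleton $\{\lambda_{i,j}\}$ is balanced. Lemma 5.2 gives $\Phi(\lambda_{i,0})\in\mathcal B_\varepsilon$. So $\Phi(\beta_i+\delta_i)\in\mathcal B_\varepsilon$ by (4.6), and $\Phi(\beta_i)\in\mathcal B_\varepsilon$ by Lemma 5.3. Lemma 5.2 also gives $\Phi(\beta_0)\in\mathcal B_\varepsilon$. The five singletons $\{\beta_j+\alpha\}$ are balanced, since $\varepsilon(\beta_j+\alpha)=0$ and $|\beta_j+\alpha|\ge1$. Now (4.7) gives $\Phi(\alpha)\in\mathcal B_\varepsilon$. ∎

## 6. A point over the valued field

Let $s$ be a root of $\wp(s)\wp(s+m)=b$. Put $\alpha=\wp(m)^{-2}$, so that we may take $\theta_\alpha=\wp(s)/\wp(m)$. The element $s$ is separable over $k(b)$. By Lemma 3.1(b) applied to $k$, it lies in $k(b)(\theta_\lambda:\lambda\in k)$.

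Choose an automorphism of this field over $k(b)$ that sends $s$ to $s+m$. It has the form $\theta_\lambda\mapsto\theta_\lambda+\varepsilon_0(\lambda)$, where $\varepsilon_0$ is additive and $\varepsilon_0(\alpha)=1$. Let $\varepsilon$ be as in Proposition 5.4.

Extend $\sigma$ to $\mathcal L$, fixing $b$. Since $\operatorname{Aut}(\mathcal L/\Omega(b))=\operatorname{Hom}(\Omega,\mathbb F_2)$, we can choose the extension so that
$$\sigma\theta_\lambda=\theta_\lambda+\varepsilon(\lambda)\qquad(\lambda\in F).$$
Then $\sigma s=s+m$ and $\sigma P=T-P$.

**Proposition 6.1.** *After possibly replacing $s$ by $s+1$, there is $Q\in E(\mathcal L)$ with $\sigma Q=Q-P$. Equivalently, $\sigma(s,Q)=g(s,Q)$.*

*Proof.* For $\lambda\in\Omega^\times$, put $\mu=\lambda^{-1/2}$ and
$$S_\lambda=\{(u,v)\in E:\ \wp(u+v)=\mu\}.$$
On this set $\wp(u)^2+\mu\wp(u)=b$. So $S_\lambda$ consists of eight points with coordinates in $\mathcal A$. By (2.1), the eight maps $R\mapsto\pm R+jT$ permute them simply transitively. For $(u,v)\in S_\lambda$,
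$$\partial(u,v)=[u^2(u^2+u+\mu)]=[u^3]=\varphi(\lambda). \tag{6.1}$$
Note that $P\in S_\alpha$ and $\sigma S_\lambda=S_{\sigma\lambda}$.

Attach to $(u,v)\in S_\lambda$ the elements $\theta=\wp(u)/\mu$ and $\eta=u+v$. They satisfy $\wp(\theta)=\lambda b$ and $\wp(\eta)=\mu$. Adding $T$ changes both $\theta$ and $\eta$ by 1. Negation changes only $\eta$.

Let $O$ be a balanced orbit of length $n$. Choose $\lambda\in O$ and $R_\lambda\in S_\lambda$, and write $\sigma^nR_\lambda=\pm R_\lambda+jT$. Applying $\sigma+1$ to $\sum_{i<n}\sigma^i\theta$ and to $\sum_{i<n}\sigma^i\eta$ gives
$$\sigma^n\theta+\theta=\varepsilon\Big(\sum_{\lambda'\in O}\lambda'\Big),\qquad\sigma^n\eta+\eta=\operatorname{Tr}\Big(\sum_{\lambda'\in O}1/\lambda'\Big).$$
These two values agree. So the sign is $+$, and $j\equiv\varepsilon(\sum_O\lambda')\pmod2$. Hence $R_O=\sum_{i<n}\sigma^iR_\lambda$ satisfies $\sigma R_O=R_O+jT$.

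By Proposition 5.4, $\Phi(\alpha)$ is a sum over finitely many balanced orbits. Let $R$ be the sum of the corresponding points $R_O$. The first component of this identity shows that
$$\sigma R=R+rT\quad\text{with }r\equiv\varepsilon(\alpha)=1\pmod 2 .$$
The second component and (6.1) show that $\partial R=\varphi(\alpha)=\partial P$. By Lemma 2.1, $P-R=2Q$ for some $Q\in E(\mathcal L)$.

Now $2(\sigma Q-Q+P)=(1-r)T$. Since $r$ is odd, it follows that
$$\sigma Q=Q-P+jT$$
for some $j\in\mathbb Z/4$. Replacing $Q$ by $P-Q$ replaces $j$ by $1-j$, so we may assume $j$ is even. If $j=2$, replace $s$ by $s+1$. This replaces $P$ by $P+2T$. ∎

## 7. Transfer to an arbitrary twist

Let $U$ be a perfect field and $\Lambda\subset\overline U$ a finite subgroup. A *descent action* on $\overline U_\Lambda$ is a continuous action of $\Gamma_U$ that extends its action on $\overline U$ and fixes $b$. By Lemma 3.1(a) and Galois descent, the fixed field is the function field of a genus zero curve over $U$. The unique pole of $b$ is a rational point of this curve. Hence
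$$\overline U_\Lambda=\overline U(w)\quad\text{with $w$ fixed by }\Gamma_U. \tag{7.1}$$

**Lemma 7.1.** *Let $C$ be a smooth projective curve over a perfect field $K$, and let $y:C\to\mathbb P^1$ be separable of degree $n$. Suppose $y$ is injective and étale on a finite set $Z\subset C(\overline K)$. Let $c_1,\dots,c_n\in C(\overline{K(y)})$ be the points of the generic fibre. Let $f_1,\dots,f_n$ be rational functions on $C_{\overline K}$ with poles only in $Z$. If $\sum f_i(c_i)\in\overline K$, then every $f_i(c_i)$ lies in $\overline K$.*

*Proof.* Otherwise, choose a place of $\overline{K(y)}$ over $\overline K$ at which some $f_i(c_i)$ is infinite. Then $c_i$ specializes to a point $z\in Z$, and the divisor $\sum c_j$ specializes to the fibre through $z$. By hypothesis, all other $c_j$ specialize outside $Z$. So exactly one term of the sum is infinite, a contradiction. ∎

The data of §6 involve only finitely many elements. We can therefore choose:

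- a subfield $k_1\subset k$ containing $m$, which is the perfect closure of a finitely generated field;
- a $\sigma$-stable subfield $M\subset\Omega$, finite over $k_1(t)$, which is the function field of a smooth projective geometrically connected curve $C/k_1$;
- a finite $\sigma$-stable subgroup $\Lambda\subset M$.

Put $\Lambda_0=\Lambda\cap k_1$ and
$$N=M(b)(\theta_\lambda:\lambda\in\Lambda),\qquad N_0=k_1(b)(\theta_\lambda:\lambda\in\Lambda_0).$$
We make the choices large enough that $s\in N_0$ and $Q\in E(N^{\rm perf})$. We also require that the point $o\in C$ defined by the absolute value be $k_1$-rational. The automorphism $\sigma$ fixes $o$ and preserves $N_0$. Its order on $N$ divides $2^e$ for some $e\ge3$.

**Proposition 7.2.** *Let $K\supset k_1$ be infinite and perfect, and let $\tau:\Gamma_K\to\mathbb Z/8$ be a homomorphism. Put $U=K(y)^{\rm perf}$, with $y$ transcendental. There exist:*

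- *a finite subgroup $\Lambda'\subset\overline U$ with $\Lambda'\cap\overline K=\Lambda_0$;*
- *a descent action on $N'=\overline U_{\Lambda'}$, acting on $N_0\subset N'$ through powers of $\sigma$;*
- *a point $Q'\in E(N'^{\rm perf})$ with $\gamma(s,Q')=g^{\tau(\gamma)}(s,Q')$ for all $\gamma\in\Gamma_U$.*

*Proof.* **Step 1: a map of odd degree.** By Artin–Schreier–Witt theory, $\tau$ lifts to $\chi:\Gamma_K\to\mathbb Z/2^e$. Let $\gamma\in\Gamma_K$ act on $M\otimes_{k_1}\overline K$ by $\sigma^{\chi(\gamma)}\otimes\gamma$. This defines a twist $C'$ of $C$ over $K$. The fixed point $o$ gives a $K$-point of $C'$.

Let $Z\subset C(\overline K)$ consist of $o$ and the poles of the elements of $\Lambda$. Choose $n\equiv1\pmod8$ so that the divisor $n\cdot o$ is very ample. Since $K$ is infinite, a general pencil in this linear system gives a $K$-morphism $y:C'\to\mathbb P^1$ of degree $n$ that is injective and étale on $Z$.

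The points of the generic fibre give embeddings $\iota_1,\dots,\iota_n:M\to\overline U$. The group $\Gamma_U$ permutes the corresponding points of $C'$, so
$$\gamma\circ\iota_i=\iota_{\gamma(i)}\circ\sigma^{\chi(\gamma)}. \tag{7.2}$$

**Step 2: the fibre product.** Put $\Lambda'=\sum_i\iota_i\Lambda$. By Lemma 7.1, if $\lambda_i\in\Lambda$ and $\sum\iota_i(\lambda_i)\in\overline K$, then all $\lambda_i$ lie in $\Lambda_0$. Hence $\Lambda'\cap\overline K=\Lambda_0$, and $\Lambda'/\Lambda_0$ is the direct sum of the groups $\iota_i\Lambda/\Lambda_0$.

Put $N_0'=\overline U_{\Lambda_0}$ and $N_i'=\overline U_{\iota_i\Lambda}$. Comparing degrees gives
$$N'=N_1'\otimes_{N_0'}\cdots\otimes_{N_0'}N_n' .$$
Fix a $k_1(b)$-embedding $N_0\subset N_0'$. Extend it to embeddings $j_i:N\to N_i'$ that induce $\iota_i$ on $M$. These identify $N_i'$ with $N\otimes_{M(b),\iota_i}\overline U(b)$.

By (7.2), $\sigma^{\chi(\gamma)}\otimes\gamma$ defines an isomorphism $N_i'\to N'_{\gamma(i)}$. These isomorphisms agree on $N_0'$. Together they define a descent action on $N'$ with
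$$\gamma\circ j_i=j_{\gamma(i)}\circ\sigma^{\chi(\gamma)}.$$
All these maps extend uniquely to perfect closures.

**Step 3: the trace.** Put $c_a=-\sum_{0\le i<a}\sigma^iP\in E(N_0)$. Then
$$g^a(s,R)=(s+am,\;R+c_a),\qquad\sigma^aQ=Q+c_a.$$
Since $\sigma P=T-P$, we have $\sigma(4P)-4P=-8P$. It follows that $\sigma^a(4P)-4P=8c_a$. Set
$$Q'=\sum_{i=1}^n j_i(Q)-\frac{n-1}{2}\,P .$$
For $a=\chi(\gamma)$ we obtain $\gamma s=s+am$ and
$$\gamma Q'=Q'+nc_a-(n-1)c_a=Q'+c_a .$$
Thus $\gamma(s,Q')=g^{\tau(\gamma)}(s,Q')$. ∎

**Proof of Theorem 2.2.** Apply Proposition 7.2, and write $N'=\overline U(w)$ as in (7.1). Let $L/K$ be the extension cut out by $\tau$. The point $(s,Q')$ is defined over $L(y^{1/2^r},w^{1/2^r})$ for some $r$, and $\operatorname{Gal}(L/K)$ acts on this field through the coefficients. Specializing the two variables to general elements of $K$ gives $\xi$. ∎

## 8. Proof of Theorem B

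Take $k=\overline{\mathbb F}_2$ and $m=\omega$, where $\omega^2+\omega=1$. The surface is
$$Y:\quad(u^2+u)(v^2+v)=s^4+s .$$
Put $\mathcal Y=k(Y)^{\rm perf}$. We first show that its field of invariants is the perfect closure of a rational function field.

Let $(s,R)$ be the generic point of $Y$. The function $r=s^2+\omega s$ is invariant, and $b=r^2+\omega^2r$. Since $x(T)=b=\wp(s^2+s)$, Lemma 2.1 gives $T'\in E(k(s)^{\rm perf})$ with $2T'=T$. The function $s^2+s$ is not invariant, so the same lemma shows that $T'$ is not defined over $k(r)^{\rm perf}$. Hence $g^*T'=T'+2T$. Using $g^*R=R-P$ and $g^*P=T-P$, we see that
$$I=4R-2P+T'$$
is invariant.

Given $r$ and $I$, there are two choices for $s$ and then four for $R$. So $[\mathcal Y:k(r,I)^{\rm perf}]\le8$, and $k(r,I)^{\rm perf}$ is the field of invariants. The coordinates $x,v$ of $I$ satisfy
$$x^2+x\wp(v)=b^2=r^4+\omega r^2.$$
With $z=r^2+x^{1/2}v$, this equation becomes
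$$(x+\omega x^{1/2})\,v=z^2+\omega z+x^2 .$$
Thus the field of invariants is $k(x,z)^{\rm perf}$. Let $f$ be a Witt vector defining the cyclic extension $\mathcal Y/k(x,z)^{\rm perf}$. Frobenius preserves its class, so we may take $f\in W_3(k(x,z))$.

Now let $a=(a_0,a_1,a_2)$ be a vector of indeterminates. Apply Theorem 2.2 to its class over $k(a)^{\rm perf}$. The field $k(\xi)$ carries a faithful action of $\mathbb Z/8$. It lies in the perfect closure of the splitting field of $a$, and that splitting field is rational over $k$.

If $k(\xi)$ had transcendence degree at most 1, Lüroth's theorem applied to a Frobenius power of it would give an element of order 8 in $\mathrm{PGL}_2(k)$. There is no such element. So $\xi$ is generic. It gives an embedding $k(x,z)\subset k(a)^{\rm perf}$ under which $f(x,z)$ has the class of $a$.

Choose $h$ so that $f$ has coefficients in $\mathbb F_{2^h}$ and $x^{2^h},z^{2^h}\in k(a)$. Since perfection does not change Galois cohomology,
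$$a\equiv f(x^{2^h},z^{2^h})\pmod{\wp W_3(k(a))}.$$
Over an infinite field $K$, every coset of $\wp W_3(K)$ is Zariski dense in $W_3$. We can therefore specialize this congruence at a representative of any given class. ∎

## 9. Proof of Theorem A

To treat base fields that do not contain $\overline{\mathbb F}_2$, we take a second trace.

**Proposition 9.1.** *If $y_0$ is transcendental over $\mathbb F_2$, then $\operatorname{ed}_{\mathbb F_2(y_0)}(\mathbb Z/8)\le2$.*

*Proof.* **Step 1: the constants.** Let $k$ be an algebraic closure of $\mathbb F_2(\alpha)$, with $\alpha$ transcendental. Choose an additive map $\varepsilon_0:k\to\mathbb F_2$ that vanishes on $\overline{\mathbb F}_2$ and has $\varepsilon_0(\alpha)=1$. The corresponding automorphism sends $s$ to $s+m$ for one of the two roots $m$ of $\wp(m)=\alpha^{-1/2}$. Use this $m$ and this $\varepsilon_0$ in §§6–7.

Enlarging $k_1$, $M$ and $\Lambda$, we may assume that $\Lambda_0\cap\overline{\mathbb F}_2$ is a finite field $\mathbb F_{2^h}$. The associated cover is generated by a root $z\in N_0$ of $z^{2^h}+z=b$. By the choice of $\varepsilon_0$, we have $\sigma z=z$.

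The field $k_1$ is the perfect closure of the function field of a smooth projective curve $D/\mathbb F_2$. Let $Z_0\subset D$ be the set of poles of the elements of $\Lambda_0$. When the finite constant field of $k_1$ is enlarged, the number of closed points of $Z_0$ stays bounded while their degrees grow. So we may assign to them distinct closed points of $\mathbb A^1_{\mathbb F_2}$ of the same degrees.

By weak approximation, there is then a separable function $y_0$ on $D$ that is injective and étale on $Z_0(\overline{\mathbb F}_2)$. Let $d$ be its degree. Let $\gamma_1,\dots,\gamma_d$ be the embeddings of $k_1$ into $k$ over $\mathbb F_2(y_0)$. By Lemma 7.1,
$$\lambda_j\in\Lambda_0\ \text{ and }\ \sum_j\gamma_j\lambda_j=0\quad\Longrightarrow\quad\text{all }\lambda_j\in\mathbb F_{2^h}. \tag{9.1}$$

**Step 2: the conjugate covers.** Let $a=(a_0,a_1,a_2)$ be a vector of indeterminates. Let $\tau$ be its class over $K=\mathbb F_2(y_0,a)^{\rm perf}$, and put $K'=Kk_1$. The trace $W_3(K')\to W_3(K)$ is surjective, so $\tau$ is the corestriction of some $\tau':\Gamma_{K'}\to\mathbb Z/8$.

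Put $U=K(y_1,\dots,y_d)^{\rm perf}$, with new indeterminates $y_j$. Set $y=\sum e_jy_j$, where $(e_j)$ is a basis of $K'/K$. Extend the $\gamma_j$ to left coset representatives of $\Gamma'=\Gamma_{UK'}$ in $\Gamma=\Gamma_U$. The elements $\gamma_jy$ are algebraically independent over $\overline K$.

Apply Proposition 7.2 to $K'$, $\tau'$ and this $y$, and extend constants to $\overline U$. We obtain a field $N'=\overline U_{\Lambda'}$ with an action of $\Gamma'$ fixing $z$, and a point $(s,Q')$.

Suppose $\sum\gamma_j\lambda_j=0$ with $\lambda_j\in\Lambda'$. Each $\gamma_j\lambda_j$ is algebraic over $K(\gamma_jy)$, so algebraic independence forces $\lambda_j\in\Lambda'\cap\overline K=\Lambda_0$. By (9.1), all $\lambda_j$ lie in $\mathbb F_{2^h}$. Thus the groups $\gamma_j\Lambda'/\mathbb F_{2^h}$ are independent.

Let $\Gamma$ act on $\overline U(z)$ fixing $z$, and put
$$N'_j=N'\otimes_{\overline U(z),\gamma_j}\overline U(z).$$
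Let $\pi_j:N'\to N_j'$ be the natural isomorphism. By independence, the tensor product $N''$ of the $N_j'$ over $\overline U(z)$ is the field $\overline U_{\sum\gamma_j\Lambda'}$.

For $\gamma\in\Gamma$, write $\gamma\gamma_j=\gamma_{j'}\eta_j$ with $\eta_j\in\Gamma'$. The rule $\gamma\pi_j=\pi_{j'}\eta_j$ defines a descent action on $N''$. By (7.1), its fixed field is $U(w)$. By the definition of corestriction, $\tau(\gamma)=\sum_j\tau'(\eta_j)$.

**Step 3: the sum.** Put $(s_j,Q_j)=\pi_j(s,Q')$, a point of $Y_{\gamma_jm}$. Write $g_j$ for the automorphism $g$ of that surface. Then
$$\gamma(s_j,Q_j)=g_{j'}^{\,\tau'(\eta_j)}(s_{j'},Q_{j'}).$$
Let $Q''=\sum Q_j$. The displayed formula shows that $\gamma Q''-Q''$ is defined over $k(s_1,\dots,s_d)$. Hence the field
$$\mathcal K=k(s_1,\dots,s_d,Q'')$$
is $\Gamma$-stable. Every $s_j$ is algebraic over $k(b)$, so $\mathcal K$ has transcendence degree at most 2 over $\mathbb F_2(y_0)$.

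Suppose $\gamma$ acts trivially on $\mathcal K$. It fixes $k$, so $j'=j$ for all $j$. It fixes each $s_j$, so $\tau'(\eta_j)=2n_j$ is even. It fixes $Q''$, so $(\sum n_j)T=0$. Therefore $\tau(\gamma)=0$.

It follows that $\tau$, regarded over $U(w)^{\rm perf}$, descends to $\mathcal K^\Gamma$. After applying a power of Frobenius, we find that $a$ is equivalent over $\mathbb F_2(y_0)(a,y_1,\dots,y_d,w)$ to a Witt vector whose three coordinates are algebraically dependent over $\mathbb F_2(y_0)$. Specializing as in §8 gives such a representative for every class over every extension of $\mathbb F_2(y_0)$. ∎

**Proof of Theorem A.** Essential dimension does not increase when the base field is enlarged. So in case (1), Theorem B and Proposition 9.1 give $\operatorname{ed}_{k_0}(\mathbb Z/8)\le2$. Equality follows from the lower bound $\operatorname{ed}_{k_0}(\mathbb Z/2^n)\ge2$ for $n\geq2$ ([L2]; see [BRV, Remark 4.2]).

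For longer Witt vectors, let $V$ be the Verschiebung. We have $\wp V=V\wp$ and
$$(a_0,a_1,a_2,0,\dots,0)+V^3(c_0,c_1,\dots)=(a_0,a_1,a_2,c_0,c_1,\dots).$$
Thus, within its class, a Witt vector can be modified three coordinates at a time without changing the earlier coordinates. Each complete block of three can be made to contribute transcendence degree at most 2. This gives the bound $n-\lfloor n/3\rfloor=\lceil2n/3\rceil$.

For (2), consider a torsor over $K\supset k_0$. If $K/k_0$ is algebraic, its essential dimension is 0. Otherwise choose $y_0\in K$ transcendental over $k_0$ and apply (1) over $k_0(y_0)$. ∎

## References

[BR] J. Buhler and Z. Reichstein, *On the essential dimension of a finite group*, Compositio Math. 106 (1997), 159–179.

[BRV] P. Brosnan, Z. Reichstein and A. Vistoli, *Essential dimension in mixed characteristic*, Doc. Math. 23 (2018); arXiv:1801.02245.

[D1] I. Dolgachev, *On elements of order $p^s$ in the plane Cremona group over a field of characteristic $p$*, Proc. Steklov Inst. Math. 264 (2009); arXiv:0811.1390.

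[D2] I. Dolgachev, *The essential and Cremona dimensions of a group*, arXiv:2507.15096.

[KM] N. Karpenko and A. Merkurjev, *Essential dimension of finite $p$-groups*, Invent. Math. 172 (2008), 491–508.

[L1] A. Ledet, *On the essential dimension of $p$-groups*, in Galois Theory and Modular Forms, Dev. Math. 11, Kluwer, 2004, 159–172.

[L2] A. Ledet, *Finite groups of essential dimension one*, J. Algebra 311 (2007), 31–37.

[M] E. M. McMillan, *A problem in the stability of periodic systems*, in Topics in Modern Physics, Colorado Associated University Press, 1971, 219–244.

[MR] A. Meyer and Z. Reichstein, *Some consequences of the Karpenko–Merkurjev theorem*, Doc. Math., Extra Volume Suslin (2010), 445–457.

[RV] Z. Reichstein and A. Vistoli, *Essential dimension of finite groups in prime characteristic*, C. R. Math. Acad. Sci. Paris 356 (2018), 463–467.

[S] A. Shukla, *The finite-degree profile of essential dimension II: cyclic $p$-groups in characteristic $p$*, arXiv:2610.09298.

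[V] J. F. Voloch, *Explicit $p$-descent for elliptic curves in characteristic $p$*, Compositio Math. 74 (1990), 247–258.
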